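\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Inviscid damping for gSQG]{On nonlinear inviscid damping for the generalized SQG equations near Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid generalized SQG equations with parameter $0<\alpha<1$ near Couette flow on $\T\times\R$. It has been suggested that for every $\alpha>0$ a forward cascade rules out nonlinear inviscid damping. We prove that, on the contrary, all small analytic perturbations exist globally and scatter, and that their velocity converges to a shear flow at the linear rates. The proof treats the nonlinearity as a superposition of linearizations around traveling waves and exploits a cancellation in the echo mechanism. We also show that around such a wave a single resonance causes norm inflation beyond any power of the frequency.
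\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

This article concerns the long-time behavior of the inviscid generalized surface quasi-geostrophic (gSQG) equations near Couette flow:
\begin{align}
\label{eq:gsqg}
\begin{split}
&\p_t\theta+y\p_x\theta+u\cdot\nabla\theta=0,\\
&u=(\p_yL\theta,-\p_xL\theta),\qquad L=(-\Delta)^{\alpha/2-1},\\
&(t,x,y)\in(0,\infty)\times\T\times\R .
\end{split}
\end{align}
The scalar $\theta$ is transported by the shear $(y,0)$ and by the velocity $u$ which it induces. The family \cite{CFMR05} connects the 2D Euler equations, $\alpha=0$, with the SQG equation \cite{CMT94}, $\alpha=1$. We assume throughout that $0<\alpha<1$.

For the Euler equations Bedrossian and Masmoudi \cite{BM15} proved \emph{nonlinear inviscid damping}: small Gevrey regular perturbations of Couette flow are mixed, and their velocity converges to a shear flow. This has been extended to channels and monotone shear flows \cite{IJ20,IJ23,MZ24}; see \cite{GL26,HIZ26} for recent developments. High regularity is needed because of chains of nonlinear resonances, called echoes \cite{DM23}.

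For $\alpha>0$ the Euler argument for global regularity is not available. Known global smooth solutions include rotating and traveling ones \cite{CCG20,GS19} and solutions on stable manifolds of unstable vortices \cite{CFMS25}. For patches with $\alpha>1$ there is a global result based on dispersion \cite{CGI19}. Inviscid damping is a natural candidate for producing an \emph{open set} of global solutions. This possibility was examined by G\'omez-Serrano, Ionescu and Jia, as reported in \cite[Section 3]{IJ22}. Their analysis of a simplified model suggests that for every $\alpha>0$ a forward cascade destroys regularity, so that damping near Couette flow fails. Accordingly, \cite[Section 1.4]{CFMS25} records as open whether for $\alpha>0$ there is a steady state with a neighborhood of perturbations which converge, or even remain smooth.

We show that Couette flow on $\T\times\R$ has such a neighborhood for all $0<\alpha<1$. To our knowledge this is the first result on nonlinear inviscid damping for any $\alpha>0$.

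Our starting point is the idea of Zillinger \cite{Zil21}, developed for the Euler equations with Deng \cite{DZ21}, that echoes are a \emph{linear} effect once one linearizes around a traveling wave. Those works use it to construct growth for linearized equations. We use it to prove nonlinear stability:
\begin{itemize}
\item In an $L^1$ norm on the Fourier side, the nonlinearity is a superposition of linearizations around single waves. It suffices to estimate each of them.
\item Around a wave, a resonant mode excites its neighbors, and these act back on it. The action back is a difference of two terms which almost cancel.
\item If $\alpha<1$, what remains of this feedback loop can be absorbed by a finite loss in the radius of analyticity.
\end{itemize}

\subsection{Traveling Waves}
For every $\eps$ the function $\eps\cos(x-ty)$ solves \eqref{eq:gsqg}. In the coordinates $(x-ty,y)$ the linearized equation around it decouples in the frequency $\eta$ with respect to $y$. It becomes the nearest neighbor system
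\begin{align}
\label{eq:chain}
\begin{split}
\p_tf_k&=\frac{\eps\eta}{2}\,(d_{k-1}f_{k-1}-d_{k+1}f_{k+1}),\qquad k\in\Z,\\
d_k&=(k^2+(\eta-kt)^2)^{\alpha/2-1}-(1+t^2)^{\alpha/2-1}.
\end{split}
\end{align}
The first term in $d_k$ describes the transport of the wave by the perturbation, and the second the transport of the perturbation by the wave. At the resonant time $t=\eta/k$ both terms nearly agree in $d_{k\pm1}$. This is the cancellation we use.

\subsection{Main Results}
We write $\bar g$ for the $x$-average of $g$ and
\[
\|g\|_r=\sum_{k\in\Z}\int_\R e^{r(|k|+|\eta|)}|\hat g(k,\eta)|\,d\eta .
\]

\begin{theorem}[Global regularity, scattering and damping]
\label{thm:main}
Let $0<\alpha<1$ and $0<\lambda\le1$. There exist $\eps_0,C>0$ such that for all real initial data with
\[
\eps:=\|\theta_{in}\|_\lambda+\|\theta_{in}\|_{L^1}\le\eps_0
\]
the following holds.
\begin{itemize}
\item Equation \eqref{eq:gsqg} has a global smooth solution. It is unique among solutions which, locally uniformly in time, are bounded in $L^1\cap L^\infty$ and have Lipschitz velocity.
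\item There are $u_\infty(y)$ and $\theta_\infty(x,y)$ with $\|u_\infty\|_{\lambda/4}+\|\theta_\infty\|_{\lambda/4}\le C\eps$ such that for all $t\ge0$
\[
\big\|\theta\big(t,x+t(y+u_\infty(y)),y\big)-\theta_\infty\big\|_{\lambda/4}\le C\eps^2(1+t)^{\alpha-1}.
\]
\item The velocity converges to a shear flow:
\begin{align*}
\|\bar u_1(t)-u_\infty\|_{\lambda/4}&\le C\eps^2(1+t)^{\alpha-2},\\
\|u_1(t)-\bar u_1(t)\|_{L^\infty}&\le C\eps(1+t)^{\alpha-1},\\
\|u_2(t)\|_{L^\infty}&\le C\eps(1+t)^{\alpha-2}.
\end{align*}
\end{itemize}
\end{theorem}

This stability holds although individual resonances are very strong.

\begin{theorem}[Norm inflation]
\label{thm:inflation}
There is $c_0=c_0(\alpha)>0$ with the following property. Let $\eps>0$, let $n\in\mathbb N$ be sufficiently large and let $\eta=4n^2$. Then the solution of \eqref{eq:chain} with $f_k(4n)=\delta_{kn}$ satisfies
\[
f_n(4n+\tfrac1{16})\ge\cosh(c_0\eps\eta^{\alpha/2}).
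\]
\end{theorem}

We add some comments on scope and on the origin of the tools.
\begin{itemize}
\item The last two rates in Theorem \ref{thm:main} are those of the traveling waves. For $\alpha\ge1$ the velocity of these waves does not decay, so the range $\alpha<1$ is the natural one.
\item By Theorem \ref{thm:inflation} the linearized evolution between two times admits no uniform bound with a finite loss of derivatives. We do not determine the critical Gevrey class, and we make no claim about domains with boundary.
\item Coordinates following the mean shear and weights which distinguish resonant modes come from \cite{BM15}. Analytic $L^1$ norms with decreasing radius and the composition estimate are in the spirit of \cite{MV11}. The cancellation is a form of the commutator structure used to define weak solutions, see \cite{CCCGW12}.
\item Unlike \cite{BM15}, we freeze the shear on dyadic time intervals and keep the change of the $x$-average inside the nonlinearity. This preserves the cancellation when one of the neighbors is the mode $k=0$.
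\end{itemize}

\subsection{Outline of the Article}
\begin{itemize}
\item In Section \ref{sec:wave} we derive \eqref{eq:chain}, explain the choice of weight and introduce waves adapted to a frozen shear.
\item In Section \ref{sec:stability} we solve the nonlinear problem on one dyadic time interval and iterate. This proves Theorem \ref{thm:main}.
\item In Section \ref{sec:inflation} we prove Theorem \ref{thm:inflation}.
\end{itemize}

\subsection{Notation}
Frequencies are denoted by $p=(k,\eta)\in\Z\times\R$. We set $|p|=|k|+|\eta|$, $\jb p=1+|p|$ and $\jb\eta=1+|\eta|$, and $\int dp$ means $\sum_k\int d\eta$. We write $e_p(x,y)=e^{ikx+i\eta y}$, $g=\int\hat g(p)e_p\,dp$, $g_{\neq}=g-\bar g$ and
\[
\|g\|_{r,N}=\int e^{r|p|}\jb p^N|\hat g(p)|\,dp .
\]
For functions of the second variable alone we also allow a constant term, that is, a point mass of $\hat g$ at zero. These are Banach algebra norms, and
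\begin{align}
\label{eq:trade}
\|g\|_{r-\varrho,N}\le C_N\varrho^{-N}\|g\|_r\qquad\text{for }0<\varrho\le\min(r,1).
\end{align}

Let $P_\mu g$ be the unique bounded solution of $(\mu-\Delta)\chi=g$, where $\mu>0$. With $c_\alpha=\pi^{-1}\sin(\pi\alpha/2)$ we have
\begin{align}
\label{eq:resolvent}
\nabla Lg=c_\alpha\int_0^\infty\mu^{\alpha/2-1}\,\nabla P_\mu g\,d\mu .
\end{align}
For $g\in L^1\cap L^\infty$ this integral converges uniformly and agrees with the Fourier multiplier. We use it as the definition of $\nabla Lg$ for any bounded $g$ for which it converges.

Finally, $\{g,h\}=\p_xg\,\p_yh-\p_yg\,\p_xh$, so that $u\cdot\nabla\theta=-\{L\theta,\theta\}$. Constants implicit in $\lesssim$ and $\approx$ depend only on $\alpha$ and $\lambda$.

\section{Traveling Wave Solutions and a Good Unknown}
\label{sec:wave}

\begin{prop}[Traveling waves]
\label{prop:waves}
The function $\eps\cos(x-ty)$ solves \eqref{eq:gsqg}. The linearized equation around it is given by \eqref{eq:chain}.
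\end{prop}

\begin{proof}
In the coordinates $(x-ty,y)$ the equation reads $\p_t\theta=\{L\theta,\theta\}$, where $L$ has the symbol $m(p)=(k^2+(\eta-kt)^2)^{\alpha/2-1}$. We compute
\[
\{Le_{p_1},e_{p_2}\}+\{Le_{p_2},e_{p_1}\}=(k_1\eta_2-k_2\eta_1)\big(m(p_2)-m(p_1)\big)e_{p_1+p_2}.
\]
This vanishes if $p_2=\pm p_1$, so the wave is a solution. The choices $p_1=(\pm1,0)$ give \eqref{eq:chain}.
\end{proof}

The following heuristic motivates our weight and is not used in the proofs. Suppose that $t$ is large and that the mode $k$ is near resonance, so that $K\approx|k|+|\eta-kt|$ is much smaller than $t$. This mode drives its neighbors at the rate $\eps\eta K^{\alpha-2}$. The wave vectors of the neighbors differ from $\pm(1,-t)$ by $O(K)$. Hence
\[
|d_{k\pm1}|\lesssim Kt^{\alpha-3},
\]
although each of the two terms in $d_{k\pm1}$ has size $t^{\alpha-2}$. If the resonant mode is given a weight $w$, the rates in the two directions become
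\[
\eps\eta K^{\alpha-2}w^{-1}\qquad\text{and}\qquad\eps\eta Kt^{\alpha-3}w .
\]
In analytic regularity one can afford rates of size $\eta t^{-1-\delta}$. Since $\alpha<1$, the choice $w=t^{1+\delta}K^{\alpha-2}$ achieves this in both directions.

Without the cancellation, the product of the two rates would be $\eps^2\eta^2t^{\alpha-2}$ for $K\approx1$, and no weight would achieve this. That is what happens at $k=1$ in any model which discards the $x$-average of the stream function.

In the nonlinear problem the mean shear changes, so the waves have to be adapted to it. For $n\ge0$ let
\[
T=2^n,\qquad t_n=2^n-1,\qquad I_n=[t_n,t_{n+1}].
\]
Then $I_n$ has length $T$ and $T\le1+t\le2T$ on $I_n$. On this interval we freeze
\[
\theta_n(y)=\bar\theta(t_n,y),\qquad U_n(y)=y+\bar u_1(t_n,y).
\]
Assuming that $U_n$ is a diffeomorphism, we define $z,v$ and $a,b,f$ by
\begin{align*}
&v=U_n(y),\qquad z=x-tv,\qquad a(v)=U_n'(y),\qquad b(v)=\theta_n'(y),\\
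&\theta(t,x,y)=\theta_n(y)+f(t,z,v).
\end{align*}
In particular $\bar f(t_n)=0$. We write $a_n,b_n,f_n$ when the index matters. The derivatives $\p_x,\p_y$ become the commuting derivations
\[
X=\p_z,\qquad D=a(v)(\p_v-t\p_z).
\]
We keep the symbols $\Delta=X^2+D^2$, $P_\mu$, $L$ and $\{\cdot,\cdot\}$ for the transformed operations. Thus
\begin{align}
\label{eq:bracket}
\{g,h\}=Xg\,Dh-Dg\,Xh=a\,(\p_zg\,\p_vh-\p_vg\,\p_zh).
\end{align}

\begin{lemma}
\label{lem:equation}
On $I_n$ equation \eqref{eq:gsqg} is equivalent to
\begin{align}
\label{eq:f}
\p_tf=b\,XLf+B(f,f),\qquad B(g,h)=\tfrac12\big(\{Lg,h\}+\{Lh,g\}\big).
\end{align}
\end{lemma}

\begin{proof}
The difference $\tilde\theta=\theta-\theta_n$ satisfies
\[
(\p_t+U_n\p_x)\tilde\theta=\theta_n'\,\p_xL\tilde\theta+\{L\tilde\theta,\tilde\theta\},
\]
and $\p_t+U_n\p_x$ becomes $\p_t$ in the new variables.
\end{proof}

The $x$-average of a bracket is a $y$-derivative. We build this into the unknown, which removes the singularity of $L$ at zero frequency.

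\begin{defi}[Good unknown]
From now on $e_p=e^{ikz+i\eta v}$. The \emph{elementary waves} are
\[
E_p=e_p\quad\text{if }k\ne0,\qquad E_p=\jb\eta^{-1}De_p=\frac{i\eta}{\jb\eta}\,a\,e_p\quad\text{if }k=0 .
\]
They do not depend on $t$. We look for solutions of \eqref{eq:f} in the form
\[
f(t)=\int c(t,p)E_p\,dp,
\]
where $c(t_n,p)=\hat f(t_n,p)$ for $k\neq0$ and $c(t_n,p)=0$ for $k=0$.
\end{defi}

The physical frequency of $E_p$ is measured by
\[
K=K(t,p)=1+|k|+|\eta-kt| .
\]
On $I_n$ we have
\begin{align}
\label{eq:orr}
|k|T\le K+|\eta|,\qquad\text{and hence}\qquad K^{-1}\le\jb p\,T^{-1}\quad\text{if }k\ne0 .
\end{align}

\section{Stability in Analytic Regularity}
\label{sec:stability}

We fix $\delta=(1-\alpha)/16$ and $\rho\in(0,1)$ such that $3\rho\sum_{n\ge0}2^{-\delta n}\le\lambda/8$. Define
\[
\rho_n=\rho T^{-\delta},\qquad\lambda_0=\tfrac78\lambda,\qquad\lambda_{n+1}=\lambda_n-3\rho_n,\qquad r_n=\lambda_n-\rho_n .
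\]
All radii $\lambda_n$ and $r_n$ are at least $3\lambda/4$. Our induction hypothesis is
\begin{align}
\label{eq:hyp}
N_n:=\|a_n-1\|_{\lambda_n,15}+\|b_n\|_{\lambda_n,15}+\|f_n(t_n)\|_{\lambda_n,15}\le\eps_1,
\end{align}
where $\eps_1\le1/8$ is small. The following theorem controls one time interval.

\begin{theorem}[One dyadic interval]
\label{thm:step}
Suppose that \eqref{eq:hyp} holds and that $\eps_1$ is sufficiently small, independently of $n$. Then \eqref{eq:f} has a real solution on $I_n$. With $j=DL\bar f$ it satisfies, for all $t\in I_n$,
\begin{align}
\|f\|_{r_n,1}&\lesssim\eps_1,\label{eq:s1}\\
\|\bar f\|_{r_n,1}+\|j\|_{r_n,1}+\|\p_tf\|_{r_n}&\lesssim\eps_1^2T^{\alpha-2},\label{eq:s2}\\
T^{-1}\|DLf_{\neq}\|_{r_n}+\|XLf\|_{r_n}&\lesssim\eps_1T^{\alpha-2}.\label{eq:s3}
\end{align}
\end{theorem}

The function $j$ is the change of the mean velocity since the time $t_n$.

\subsection{The Resonance Mechanism}
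\label{sec:mechanism}
Since $a$ and $b$ depend on $v$, the interaction of two waves is spread over nearby frequencies. We say that a function $g$ has \emph{size $S$ at the frequency $p$} if
\[
g=\int E_{(k,\eta+\zeta)}\,d\nu(\zeta),\qquad\int e^{\lambda_n|\zeta|}\jb\zeta^9\,d|\nu|(\zeta)=S,
\]
where $\nu$ is the sum of a point mass at $0$ and an integrable density. For $k\neq0$ and $g=e_p\beta(v)$ we take $\nu=\hat\beta$. For $k=0$ and $g=D(e_p\gamma(v))$ we take $d\nu=\jb{\eta+\zeta}\,d\hat\gamma$.

The next lemma collects the coefficients of the linearization around an elementary wave. Its proof is given in Section \ref{sec:coefficients}.

\begin{lemma}[Coefficient estimates]
\label{lem:coeff}
Assume \eqref{eq:hyp} and let $t\in I_n$. For all $p$,
\begin{align}
\label{eq:lin}
\|e_p^{-1}XLE_p\|_{\lambda_n,9}\lesssim|k|K^{\alpha-2},\qquad\|e_p^{-1}DLE_p\|_{\lambda_n,9}\lesssim K^{\alpha-1}.
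\end{align}
Let further $p=p_1+p_2$ and $K_i=K(t,p_i)$. Then $B(E_{p_1},E_{p_2})$ has a size $S=S(p_1,p_2)$ at the frequency $p$ which satisfies both
\begin{align}
S&\lesssim\jb{p_1}\jb{p_2}\big(K_1^{\alpha-2}+K_2^{\alpha-2}\big),\label{eq:I}\\
S&\lesssim K\min(K_1,K_2)^{\alpha-2}\Big(|k|+\frac{(|k_1|+|k_2|)K}{\max(K_1,K_2)}\Big).\label{eq:II}
\end{align}
If $k_1=k_2=0$, then $S=0$.
\end{lemma}

Estimate \eqref{eq:II} expresses the cancellation in $d_{k\pm1}$. Guided by Section \ref{sec:wave}, we define on $I_n$
\[
w(t,p)=1+T^{1+3\delta}\big(K+4\rho^{-1}T^\delta\big)^{\alpha-2}.
\]
The added term flattens the peak of $w$ and thus limits its time derivative.

\begin{lemma}
\label{lem:weight}
The weight has the following properties.
\begin{enumerate}
\item[(W1)] $K^{\alpha-2}\lesssim T^{-1-\delta}w$.
\item[(W2)] $w\lesssim1$ if $K\ge T/4$, and $w\lesssim T^{1+3\delta}K^{-1}$ if $K\le T/4$. In particular $w\lesssim T^2$, and $w\lesssim\jb p^2$ if $k\ne0$.
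\item[(W3)] $w(t,k,\eta+\zeta)\le\jb\zeta^2w(t,k,\eta)$.
\item[(W4)] $\p_tw\le\big(2T^{-1}+\frac12\rho T^{-1-\delta}|\eta|\big)w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(W1) follows from $K+4\rho^{-1}T^\delta\lesssim T^\delta K$. For (W2) we use $3\delta\le1-\alpha$ and $K^{\alpha-2}\le K^{-1}$. If $k\ne0$ and $K\le T/4$, then $|\eta|\ge3T/4$ by \eqref{eq:orr}, which gives the last claim of (W2). (W3) holds since $K\ge1$ changes by at most $|\zeta|$. Finally, $|\p_tK|\le|k|$ and \eqref{eq:orr} give
\[
\frac{\p_tw}{w}\le\frac{2|k|}{K+4\rho^{-1}T^\delta}\le\frac2T\cdot\frac{K+|\eta|}{K+4\rho^{-1}T^\delta},
\]
which implies (W4).
\end{proof}

The core of the proof is that this one weight works around every wave.

\begin{prop}[Echo estimate]
\label{prop:echo}
Let $\jb{p_1}\le\jb{p_2}$ and $p=p_1+p_2$. Then
\[
w(p)\,S(p_1,p_2)\lesssim T^{-1-\delta}\jb{p_1}^5\jb{p_2}\,w(p_1)w(p_2).
\]
\end{prop}

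\begin{proof}
We think of $p_1$ as the underlying wave. Note that $S\lesssim\jb{p_1}\jb{p_2}$ always holds, by \eqref{eq:I}.

\underline{A wave at high frequency, $\jb{p_1}\ge T/4$:}
By (W2) we have $w(p)\lesssim T^2\lesssim T^{-2}\jb{p_1}^4$, which suffices.

\underline{A shear, $k_1=0$:}
Here $K_1=\jb{p_1}$. By (W3) and (W1),
\[
w(p)\le\jb{p_1}^2w(p_2),\qquad 1\le\jb{p_1}^2K_1^{\alpha-2}\lesssim\jb{p_1}^2T^{-1-\delta}w(p_1).
\]
We multiply these inequalities with the bound on $S$.

In the remaining cases $k_1\ne0$ and $\jb{p_1}<T/4$. Then $K_1\ge3T/4$ by \eqref{eq:orr}.

\underline{Non-resonant output, $K\ge T/4$:}
Now $w(p)\lesssim1$, and the claim follows from \eqref{eq:I} and (W1).

\underline{Resonant output, $K<T/4$:}
We have $K_2\ge K_1-K\ge T/2$. Hence \eqref{eq:II} and (W2) yield
\[
w(p)S\lesssim T^{\alpha-2+3\delta}\big(|k|T+(|k_1|+|k_2|)K\big).
\]
We claim that the last factor is $\lesssim\jb{p_1}\jb{p_2}$. If $k\ne0$, then \eqref{eq:orr} gives $|k|T\le\frac43|\eta|\lesssim\jb{p_2}$, and
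\[
(|k_1|+|k_2|)K\le(|k|+2|k_1|)T\le3|k_1|\,|k|T .
\]
If $k=0$, then $|k_2|=|k_1|$ and $K=\jb\eta\lesssim\jb{p_2}$. This proves the claim. We conclude since $\alpha-2+3\delta\le-1-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
We expand $f$ in elementary waves and re-expand each interaction by means of its measure $\nu$. Then \eqref{eq:f} is implied by the integral equation
\begin{align}
\label{eq:c}
c(t)=c(t_n)+\int_{t_n}^t\mathcal Lc+\mathcal B(c,c)\,ds .
\end{align}
Here $\mathcal L$ corresponds to $bXL$ and acts only on modes with $k\ne0$, while $\mathcal B$ corresponds to $B$.

\underline{The norm:}
Let $r(t)=\lambda_n-\rho T^{-1-\delta}(t-t_n)$, so that $r(t_{n+1})=r_n$. Define
\begin{align*}
M(t,p)&=\exp\Big(-\int_{t_n}^t\frac3T+|k|K(s,p)^{\alpha-2}\,ds\Big),\\
A(t,p)&=e^{r(t)|p|}\jb p^7\,w(t,p)M(t,p),\\
\Gamma(t,p)&=\tfrac12\rho T^{-1-\delta}\jb p+|k|K^{\alpha-2}.
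\end{align*}
Since $\int_\R|k|K^{\alpha-2}ds\le2/(1-\alpha)$, we have $M\approx1$. By (W4) and (W3),
\begin{align}
\label{eq:A}
\p_tA\le-\Gamma A,\qquad A(t,k,\eta+\zeta)\lesssim e^{\lambda_n|\zeta|}\jb\zeta^9A(t,k,\eta).
\end{align}
We work in the Banach space $Y$ with norm
\[
\|c\|_Y=\sup_{t\in I_n}\int A|c|\,dp+\int_{I_n}\int\Gamma A|c|\,dp\,dt .
\]
Suppose that $c(t)=c^0+\int_{t_n}^tF\,ds$. Differentiating $A\,(|c^0|+\int_{t_n}^t|F|\,ds)$ in time and using \eqref{eq:A}, we obtain
\begin{align}
\label{eq:duhamel}
\|c\|_Y\le2\int A(t_n)|c^0|\,dp+2\int_{I_n}\int A|F|\,dp\,dt .
\end{align}

\underline{Existence:}
The data $c(t_n)$ vanish for $k=0$. Thus (W2) and \eqref{eq:hyp} give
\[
\int A(t_n)|c(t_n)|\,dp\lesssim\eps_1.
\]
By \eqref{eq:lin}, \eqref{eq:hyp} and \eqref{eq:A},
\[
\int A|\mathcal Lc|\,dp\lesssim\eps_1\int|k|K^{\alpha-2}A|c|\,dp\le\eps_1\int\Gamma A|c|\,dp .
\]
For $\jb{p_1}\le\jb{p_2}$ we have $\jb{p_1+p_2}\le2\jb{p_2}$, so Proposition \ref{prop:echo} implies
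\[
A(p_1+p_2)S(p_1,p_2)\lesssim T^{-1-\delta}\jb{p_2}A(p_1)A(p_2)\lesssim\Gamma(p_2)A(p_1)A(p_2).
\]
By symmetry and \eqref{eq:A} it follows that
\[
\int_{I_n}\int A|\mathcal B(c,c')|\,dp\,dt\lesssim\|c\|_Y\|c'\|_Y .
\]
Together with \eqref{eq:duhamel}, these bounds show that the right-hand side of \eqref{eq:c} is a contraction on a ball of radius $C\eps_1$ in $Y$, provided $\eps_1$ is small. The iteration preserves the symmetry $c(t,-p)=\overline{c(t,p)}$. We obtain a real solution with
\begin{align}
\label{eq:cbound}
\sup_{t\in I_n}\int e^{r_n|p|}\jb p^7|c(t,p)|\,dp\lesssim\eps_1 .
\end{align}
This gives \eqref{eq:s1}. Combined with \eqref{eq:lin} and \eqref{eq:orr}, it also gives \eqref{eq:s3}.

\underline{The average:}
Only pairs with $k_1=-k_2\ne0$ contribute to the modes $k=0$. For such pairs $K=\jb p$, and \eqref{eq:II} and \eqref{eq:orr} give
\[
\jb p\,S\lesssim\jb p^3|k_1|\min(K_1,K_2)^{\alpha-3}\lesssim T^{\alpha-3}\jb{p_1}^7\jb{p_2}^7 .
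\]
We integrate in time, starting from zero data, and use \eqref{eq:cbound}. Thus
\begin{align}
\label{eq:zero}
\int e^{r_n|\eta|}\jb\eta\,|c(t,0,\eta)|\,d\eta\lesssim\eps_1^2T^{\alpha-2}.
\end{align}
By \eqref{eq:lin} this yields the bounds on $\bar f$ and $j$ in \eqref{eq:s2}.

\underline{The time derivative:}
By \eqref{eq:lin} and \eqref{eq:orr}, the size of $bXLE_p$ is $\lesssim\eps_1T^{\alpha-2}\jb p^3$. If $k_1k_2\ne0$, then \eqref{eq:I} and \eqref{eq:orr} give $S\lesssim T^{\alpha-2}\jb{p_1}^3\jb{p_2}^3$. In both cases we apply \eqref{eq:cbound}. If $k_1=0$ or $k_2=0$, we use $S\lesssim\jb{p_1}\jb{p_2}$ together with \eqref{eq:zero} and \eqref{eq:cbound}. This proves the bound on $\p_tf$.
\end{proof}

\subsection{Proof of the Coefficient Estimates}
\label{sec:coefficients}
Formula \eqref{eq:resolvent} reduces the nonlocal operator $L$ to differential operators. For those the cancellation is the familiar expression of the Euler nonlinearity through the Reynolds stress.

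\begin{proof}[Proof of Lemma \ref{lem:coeff}]
We abbreviate $|\beta|_N=\|\beta\|_{\lambda_n,N}$ for functions of $v$. If $g$ is a multiple of $e_p$ by such a function, we write $[g]_N=|e_p^{-1}g|_N$. With $\xi=\eta-kt$ we have $D(e_p\beta)=e_p\,a\,(i\xi+\p_v)\beta$. Hence
\begin{align}
\label{eq:Dbound}
[Dg]_N\lesssim K[g]_{N+1}\qquad\text{for }N\le14 .
\end{align}

\underline{The resolvent:}
Let $\kappa>0$ and $1\le N\le15$, and consider the equation
\[
\big(\kappa\pm a(i\xi+\p_v)\big)h=\beta .
\]
Put $q=a^{-1}-1$, so that $|q|_{15}\le1/7$. Let $R$ be the Fourier multiplier with symbol $(\kappa\pm i(\xi+\zeta))^{-1}$. After division by $a$, the ansatz $h=R\tilde h$ leads to
\[
(1+q\,\kappa R)\tilde h=(1+q)\beta .
\]
Since $\kappa R$ has norm at most one, a Neumann series gives a solution with $|\tilde h|_N\le2|\beta|_N$. Thus $|h|_N\le2\kappa^{-1}|\beta|_N$. If $\kappa\ge1$, then $\kappa+|\xi|\le\jb\zeta(\kappa+|\xi+\zeta|)$, and therefore also
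\[
|h|_{N-1}\lesssim(\kappa+|\xi|)^{-1}|\beta|_N.
\]

On the $k$-th mode we have $\mu-\Delta=(\kappa-D)(\kappa+D)$ with $\kappa^2=\mu+k^2$. Applying the above twice, we obtain
\begin{align}
\label{eq:Pbound}
[P_\mu g]_{15}\lesssim\kappa^{-2}[g]_{15},\qquad\text{and}\qquad[P_\mu g]_{13}\lesssim\frac{[g]_{15}}{\mu+K^2}\quad\text{if }\kappa\ge1 .
\end{align}

Let $\chi=P_\mu E_p$. We claim that for all $p$ and all $\mu>0$
\begin{align}
\label{eq:chi}
[X\chi]_{11}\lesssim\frac{|k|}{\mu+K^2},\qquad[D\chi]_{11}\lesssim\frac{K}{\mu+K^2},\qquad[\p_v\chi]_{11}\lesssim\frac{\jb\eta}{\mu+K^2}.
\end{align}
If $\kappa\ge1$, this follows from \eqref{eq:Pbound} and $[E_p]_{15}\lesssim1$. Otherwise $k=0$, $\mu<1$ and $K=\jb\eta$. In that case $X\chi=0$ and
\[
a\,\p_v\chi=D\chi=\jb\eta^{-1}D^2P_\mu e_p=\jb\eta^{-1}(\mu P_\mu-1)e_p .
\]
The first estimate in \eqref{eq:Pbound} bounds this by $CK^{-1}$, which proves \eqref{eq:chi}.

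Since $c_\alpha\int_0^\infty\mu^{\alpha/2-1}(\mu+K^2)^{-1}d\mu=K^{\alpha-2}$, the estimates \eqref{eq:lin} follow.

\underline{Estimating \eqref{eq:I}:}
Write $E_i=E_{p_i}$ and $\chi_i=P_\mu E_i$. Then
\[
B(E_1,E_2)=\frac{c_\alpha}2\int_0^\infty\mu^{\alpha/2-1}\,\Xi\,d\mu,\qquad\Xi=\{\chi_1,E_2\}+\{\chi_2,E_1\}.
\]
For $k\ne0$, the last expression in \eqref{eq:bracket} and \eqref{eq:chi} give
\[
[\{\chi_1,E_2\}]_9\lesssim\frac{|k_1|\jb{\eta_2}+\jb{\eta_1}|k_2|}{\mu+K_1^2}.
\]
For $k=0$ we use that $\{g,h\}=D(h\,Xg)-X(h\,Dg)$. Since $X$ annihilates products with total frequency $k=0$,
\begin{align}
\label{eq:flux}
\Xi=D\Phi,\qquad\Phi=E_2X\chi_1+E_1X\chi_2 .
\end{align}
The size of $\Xi$ is then at most $\jb\eta[\Phi]_{10}$, and $\Phi=0$ if $k_1=k_2=0$. Otherwise we use \eqref{eq:chi} and $\jb\eta|k_1|=\jb\eta|k_2|\lesssim\jb{p_1}\jb{p_2}$. In all cases $\Xi$ has size
\[
\lesssim\jb{p_1}\jb{p_2}\Big(\frac1{\mu+K_1^2}+\frac1{\mu+K_2^2}\Big).
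\]
Integration in $\mu$ gives \eqref{eq:I}.

\underline{Estimating \eqref{eq:II}:}
For commuting derivations $X,D$ one has the identity
\[
\{\chi,\Delta\chi\}=(D^2-X^2)(X\chi\,D\chi)+XD\big((X\chi)^2-(D\chi)^2\big).
\]
We insert $E_i=(\mu-\Delta)\chi_i$ into $\Xi$. The terms containing the factor $\mu$ cancel by antisymmetry. With $\Sigma=X\chi_1D\chi_2+X\chi_2D\chi_1$, polarization then yields
\[
\Xi=(X^2-D^2)\Sigma-2XD(X\chi_1X\chi_2-D\chi_1D\chi_2).
\]
In the same way,
\[
\Phi=-D\Sigma+X(\mu\chi_1\chi_2-X\chi_1X\chi_2+D\chi_1D\chi_2).
\]
For $k=0$ the function $\Phi$ in \eqref{eq:flux} therefore equals $-D\Sigma$, and $\jb\eta=K$.

The outer derivatives now act at the output frequency $p$. By \eqref{eq:Dbound} and \eqref{eq:chi}, in all cases $\Xi$ has size
\[
\lesssim\frac{K^2(|k_1|K_2+|k_2|K_1)+|k|KK_1K_2}{(\mu+K_1^2)(\mu+K_2^2)} .
\]
We bound the larger factor in the denominator from below by $\max(K_1,K_2)^2$ and integrate in $\mu$. This gives \eqref{eq:II}.
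\end{proof}

\subsection{Proof of Stability in Theorem \ref{thm:main}}
To pass from one interval to the next we need a composition estimate.

\begin{lemma}
\label{lem:comp}
Let $h_1,h_2$ be real functions of $v$ with $\|h_i\|_r\le\varrho$. Then $H^\sharp(z,v)=H(z+h_1(v),v+h_2(v))$ satisfies
\[
\|H^\sharp\|_r\le\|H\|_{r+\varrho},\qquad\|H^\sharp-H\|_r\le\varrho\|H\|_{r+\varrho,1}.
\]
If $j$ is real and $\|j\|_{r+\varrho,1}\le\varrho\le\frac12$, then $\id+j$ is a diffeomorphism of $\R$. Its inverse is $\id+\tilde\jmath$ with $\|\tilde\jmath\|_r\le\varrho$.
\end{lemma}

\begin{proof}
By the algebra property,
\[
\|e^{i(kh_1+\eta h_2)}\|_r\le e^{\varrho|p|},\qquad\|e^{i(kh_1+\eta h_2)}-1\|_r\le\varrho|p|e^{\varrho|p|}.
\]
We multiply by $e_p\hat H(p)$ and integrate in $p$ to obtain the first two claims. They show that $h\mapsto-j\circ(\id+h)$ maps the ball $\|h\|_r\le\varrho$ to itself, with Lipschitz constant at most $\|j'\|_{r+\varrho}\le\frac12$. Its fixed point is $\tilde\jmath$. Since $|j'|\le\frac12$, the map $\id+j$ is a diffeomorphism.
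\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\underline{The initial time:}
The function $|\eta|^{\alpha-1}$ is locally integrable and $|\hat\theta_{in}|\lesssim\|\theta_{in}\|_{L^1}$. Hence $\|\bar u_1(0)\|_\lambda\lesssim\eps$. The functions $a_0-1$, $b_0$ and $f_0(0)$ are the compositions of $\p_y\bar u_1(0)$, $\p_y\bar\theta_{in}$ and $(\theta_{in})_{\neq}$ with $U_0^{-1}$. We apply Lemma \ref{lem:comp} with $r=15\lambda/16$ and $\varrho=C\eps$, and then \eqref{eq:trade}. This gives $N_0\le C_0\eps$. We set $\eps_1=2C_0\eps$.

\underline{Updating the shear:}
Assume \eqref{eq:hyp} and let $f=f_n$ be the solution given by Theorem \ref{thm:step}. We evaluate $f$ and $j$ at the time $t_{n+1}$. Then
\[
U_{n+1}=(\id+j)\circ U_n,\qquad\theta_{n+1}=\theta_n+\bar f\circ U_n .
\]
By \eqref{eq:s2} there is $\varrho=C\eps_1^2T^{\alpha-1}$ such that $\|j\|_{r_n,1}\le\varrho/(2T)$. For small $\eps_1$ we have $\varrho\le\rho_n$ for all $n$, because $\delta\le1-\alpha$. Lemma \ref{lem:comp} thus gives $(\id+j)^{-1}=\id+\tilde\jmath$ with $\|\tilde\jmath\|_{r_n-\rho_n}\le\varrho/(2T)$.

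At the time $t_{n+1}$ the old coordinates are expressed through the new ones by
\[
(z,v)\mapsto(z-t_{n+1}\tilde\jmath(v),\,v+\tilde\jmath(v)).
\]
Both shifts have norm at most $\varrho$. Denoting composition with this map by $\sharp$, we have
\[
a_{n+1}=(a_n+a_nj')^\sharp,\qquad b_{n+1}=(b_n+a_n\p_v\bar f)^\sharp,\qquad f_{n+1}(t_{n+1})=(f_{\neq})^\sharp .
\]
Moreover, $\|f_{\neq}-f_n(t_n)\|_{r_n}\lesssim\eps_1^2T^{\alpha-1}$ by the bound on $\p_tf$. By Lemma \ref{lem:comp}, \eqref{eq:s1} and \eqref{eq:s2}, the three differences
\[
a_{n+1}-a_n,\qquad b_{n+1}-b_n,\qquad f_{n+1}(t_{n+1})-f_n(t_n)
\]
are therefore $\lesssim\eps_1^2T^{\alpha-1}$ in the norm $\|\cdot\|_{r_n-\rho_n}$.

Since $\lambda_{n+1}=r_n-2\rho_n$, estimate \eqref{eq:trade} yields
\[
N_{n+1}\le N_n+C\eps_1^2T^{\alpha-1}\rho_n^{-15}\le N_n+C'\eps_1^2\,2^{-\delta n}.
\]
Hence $N_{n+1}\le C_0\eps+C''\eps_1^2\le\eps_1$ if $\eps_0$ is small. By induction \eqref{eq:hyp} holds for all $n$.\underline{Global existence and uniqueness:}
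We have constructed a global smooth solution, with velocity given by \eqref{eq:resolvent}. On bounded time intervals all spatial derivatives of $\theta$ and $u$ are bounded. Thus $\theta$ is transported by a smooth measure preserving flow and remains in $L^1\cap L^\infty$. In particular, $u$ is the velocity prescribed in \eqref{eq:gsqg}. By interpolation, $\nabla\theta\in L^s$ for all $s>1$.

Let $h$ be the difference to a second solution in the stated class, and choose $1<q<\min(2,\frac1{1-\alpha})$. The part of its velocity $u[h]$ with $k=0$ and $|\eta|\le1$ is bounded in $L^\infty$ by $C_q\|h\|_{L^q}$, by the Hausdorff--Young inequality. The rest is bounded in $L^2$ by $C\|h\|_{L^2}$. The function $h$ solves a transport equation with source $-u[h]\cdot\nabla\theta$. Gronwall's lemma in $L^q\cap L^2$ then gives $h=0$.

\underline{Damping and scattering:}
For $t\in I_n$ we have
\[
y+\bar u_1(t)=U_n+j(t)\circ U_n .
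\]
As long as $\|U_n-\id\|_{\lambda/4}\le\lambda/4$, Lemma \ref{lem:comp} and \eqref{eq:s2} give
\[
\|j(t)\circ U_n\|_{\lambda/4}\lesssim\eps^2T^{\alpha-2}.
\]
These bounds are summable in $n$, so $\|U_n-\id\|_{\lambda/4}\lesssim\eps$ for all $n$. It also follows that $U_n$ converges to some $U_\infty=\id+u_\infty$, with
\[
\|U_\infty-U_n\|_{\lambda/4}+\|\bar u_1(t)-u_\infty\|_{\lambda/4}\lesssim\eps^2T^{\alpha-2}.
\]
The other two velocity estimates follow from \eqref{eq:s3}, since $u_1-\bar u_1=DLf_{\neq}$ and $u_2=-XLf$.

Finally, let $\Theta(t,x,y)=\theta(t,x+tU_\infty(y),y)$. For $t\in I_n$,
\[
\Theta=\theta_n(y)+f_n\big(t,x+t(U_\infty-U_n)(y),U_n(y)\big).
\]
Hence $\p_t\Theta$ is the sum of $\p_tf_n$ and $(U_\infty-U_n)\p_zf_n$, with $f_n$ evaluated at the same point. Both shifts are $\lesssim\eps$ in $\|\cdot\|_{\lambda/4}$. Lemma \ref{lem:comp}, \eqref{eq:s1} and \eqref{eq:s2} thus give
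\[
\|\p_t\Theta\|_{\lambda/4}\lesssim\eps^2(1+t)^{\alpha-2}.
\]
This is integrable because $\alpha<1$. The function $\theta_\infty=\theta_{in}+\int_0^\infty\p_t\Theta\,dt$ has the claimed properties.
\end{proof}

\section{Norm Inflation around Traveling Waves}
\label{sec:inflation}

The cancellation is effective when the physical frequency of the resonant mode is much smaller than $t$. We now consider $k\approx t$, where it gives no gain. The mechanism is that of the instability of Kolmogorov flow \cite{MS61}: exactly one coefficient $d_k$ is positive.

\begin{proof}[Proof of Theorem \ref{thm:inflation}]
Let $t=4n+s$ with $0\le s\le1/16$, and put
\[
F_l=f_{n+l},\qquad\sigma_l=n^{2-\alpha}d_{n+l},\qquad\omega=2\eps n^\alpha .
\]
Then \eqref{eq:chain} is the real linear ODE on $\ell^2$
\[
F_l'=\omega(\sigma_{l-1}F_{l-1}-\sigma_{l+1}F_{l+1}),\qquad F_l(0)=\delta_{l0}.
\]

\underline{The coefficients:}
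We have $\eta-(n+l)t=-ns-lt$. For $|l|\le1$, uniformly in $s$,
\[
\sigma_l\to(1+(s+4l)^2)^{\alpha/2-1}-16^{\alpha/2-1}\qquad\text{as }n\to\infty .
\]
Here $1+(4-s)^2>16.5$. For $|l|\ge2$ we have $|ns+lt|\ge7n$. Thus, for large $n$,
\[
0.7\le\sigma_0\le1,\qquad-0.26\le\sigma_l\le-c_1<0\quad\text{for }l\ne0,
\]
with $c_1=c_1(\alpha)$. Since $|\p_tm(p)|\le m(p)$, we also have $|\sigma_l'|\lesssim1$ for all $l$.

Let $W=\sum_{l\ne0}|\sigma_l|F_l^2$ and $Q=\sigma_0F_0^2-W=\sum_l\sigma_lF_l^2$. The terms containing $\omega$ cancel in the derivative of $Q$, so
\[
|Q'|\lesssim\|F\|_{\ell^2}^2 .
\]
A direct calculation also gives
\[
F_0''=\omega^2\sum_\pm|\sigma_{\pm1}|\,(\sigma_0F_0-\sigma_{\pm2}F_{\pm2})+O(\omega\|F\|_{\ell^2}).
\]

\underline{The bootstrap:}
Consider the maximal interval $[0,s_*]\subset[0,1/16]$ on which
\[
F_0\ge\tfrac12,\qquad W\le2\sigma_0F_0^2 .
\]
There $\|F\|_{\ell^2}\lesssim F_0$ and
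\[
|\sigma_{\pm2}F_{\pm2}|\le(0.26\,W)^{1/2}\le0.87\,\sigma_0F_0 .
\]
For large $n$ it follows that $F_0''\ge c_2^2\omega^2F_0$, with $c_2=c_2(\alpha)>0$. Since $F_0'(0)=0$, we obtain $F_0'\ge0$ and
\[
F_0(s)\ge F_0(s')\cosh(c_2\omega(s-s'))\qquad\text{for }0\le s'\le s\le s_* .
\]
In particular $F_0\ge1$ and $\int_0^sF_0^2\,ds'\le(c_2\omega)^{-1}F_0(s)^2$. As $Q(0)>0$, this gives $Q\ge-C\omega^{-1}F_0^2$. Hence $W\le\frac32\sigma_0F_0^2$ for large $n$.

Both bootstrap assumptions have improved, so $s_*=1/16$. Therefore $F_0(1/16)\ge\cosh(c_2\omega/16)$. Since $\omega=2^{1-\alpha}\eps\eta^{\alpha/2}$, this is the claim.
\end{proof}

In summary, for $0<\alpha<1$ a single resonance around an arbitrarily small wave can amplify a mode by a stretched exponential of its frequency. Nevertheless, the resonances together cost only a finite part of the radius of analyticity, and Couette flow is asymptotically stable.

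\end{document}
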